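\documentclass[reqno,11pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\titleformat{\section}{\normalfont\large\bfseries\filcenter}{\S\thesection.}{1ex}{}
\titleformat{\subsection}{\normalfont\bfseries\filcenter}{\S\thesubsection.}{1ex}{}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\er}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mb}{\overline{m}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\Rem}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Payne--P\'olya--Weinberger sum conjecture in high dimensions}
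\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in all sufficiently high dimensions $d$, the ball maximises the ratio $(\lambda_2+\dots+\lambda_{d+1})/\lambda_1$ of Dirichlet eigenvalues among all bounded domains. This confirms, in those dimensions, a conjecture going back to Payne, P\'olya and Weinberger (1956). The obstacle is that the test functions have to follow the anisotropy of the domain, which rules out the usual rearrangement argument. We use dimension-dependent radial test functions, as Filonov, Levitin, Polterovich and Sher did for Neumann balls, but tune them to a real-valued effective dimension determined by the ground state. The remaining tools are an anisotropic Hardy inequality and concentration estimates in a boundary layer.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain, and let
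\[
0<\lambda_1(\Omega)<\lambda_2(\Omega)\le\lambda_3(\Omega)\le\dots
\]
be the eigenvalues, repeated according to multiplicity, of the Dirichlet problem
\[
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega).
\]
For the unit ball, $\lambda_1=j_{d/2-1,1}^2$ and $\lambda_2=\dots=\lambda_{d+1}=j_{d/2,1}^2$, where $j_{\nu,1}$ is the first positive zero of the Bessel function $J_\nu$.

In 1956, Payne, P\'olya and Weinberger \cite{PPW} showed that every planar domain satisfies $\lambda_2/\lambda_1\le3$ and $(\lambda_2+\lambda_3)/\lambda_1\le6$, and conjectured that both ratios are largest for the disk. In dimension $d$ the two conjectures read
\begin{equation}\label{eq:first}
\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\le\frac{j_{d/2,1}^2}{j_{d/2-1,1}^2}
\end{equation}
and
\begin{equation}\label{eq:sum}
\frac{\lambda_2(\Omega)+\dots+\lambda_{d+1}(\Omega)}{\lambda_1(\Omega)}\le d\,\frac{j_{d/2,1}^2}{j_{d/2-1,1}^2},
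\end{equation}
see \cite{AB93,Ash99,Hen}. Inequality \eqref{eq:first} was proved by Ashbaugh and Benguria \cite{AB92}, who combined a ratio of Bessel functions, used as a test function, with the rearrangement technique of Chiti \cite{Chi}.

The stronger inequality \eqref{eq:sum} is known as the \emph{sum conjecture}. To the best of our knowledge, it has not been established in any dimension. The planar constant $6$ was successively lowered in \cite{Bra,HP,Mar,ChZh}, and a numerical study can be found in \cite{LY}. In general dimension, Ashbaugh and Benguria \cite{AB93} obtained the bound
\begin{equation}\label{eq:d+4}
\frac{\lambda_2(\Omega)+\dots+\lambda_{d+1}(\Omega)}{\lambda_1(\Omega)}\le d+4
\end{equation}
together with some refinements. For comparison, the right-hand side of \eqref{eq:sum} equals
\[
d+4-\frac{8a}{3}\left(\frac2d\right)^{2/3}+O\left(d^{-1}\right)\qquad\text{as }d\to\infty,\qquad a\approx1.8558.
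\]
The closest sharp result we know of is the recent theorem of Li, Tang and Zhang \cite{LTZ}: the ball maximises the \emph{harmonic} mean of the $d$ normalised gaps $(\lambda_k-\lambda_1)/\lambda_1$, $2\le k\le d+1$. A Neumann counterpart was proved in \cite{HLT}. Conjecture \eqref{eq:sum} makes the same claim for the \emph{arithmetic} mean.

We prove the sum conjecture in all but finitely many dimensions.

\begin{theorem}\label{thm:main}
There exists $d_0$ such that inequality \eqref{eq:sum} holds for every $d\ge d_0$ and every bounded domain $\Omega\subset\R^d$. Equality holds if and only if $\Omega$ is a ball, up to a set of capacity zero.
\end{theorem}

\begin{remark}
No convexity, symmetry or boundary regularity is assumed. We have not computed $d_0$, and the constants produced by our argument are large. The conjecture in low dimensions, including the original planar case, is not settled here.
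\end{remark}

Our test functions resemble those in the proof, by Filonov, Levitin, Polterovich and Sher \cite{FLPS}, of P\'olya's conjecture for Neumann balls. They estimate the lowest eigenvalue in each angular momentum sector by testing with a spherical harmonic times a radial profile, which is tuned to the dimension and lives in a thin layer next to the boundary. We work with harmonics of degree one on an arbitrary domain. The profile itself is that of Ashbaugh and Benguria. What is new is that we take it from a ball of a \emph{different}, generally non-integer, dimension.

To bound the arithmetic mean of the gaps, one needs $d$ test functions with comparable norms, and so the spheres on which the profile is constant must be replaced by ellipsoids $\{|\omega x|=\text{const}\}$. Here $\omega$ is a positive matrix with $\Tr\omega=d$. Rearrangement with respect to these ellipsoids loses too much. Instead, we use a Hardy inequality which shows that, across the boundary layer, the problem behaves like a radial one in the \emph{effective dimension}
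\[
n=d\left(\frac{\Tr\omega^3}{d}\right)^{-1/2}\le d.
\]
Let $\eps^2=d^{-1}\Tr(\omega-\operatorname{Id})^2$ measure the anisotropy. Passing from $d$ to $n$ lowers the bound for the ratio in \eqref{eq:sum} by at least a constant times $d^{-2/3}\eps^2$, whereas all the errors add up to $O(d^{-1}\eps^2)$. Both quantities vanish with $\eps$, and this is why an asymptotic argument yields an exact inequality.

\subsection*{Plan of the paper}
\addcontentsline{toc}{subsection}{Plan of the paper}
In \S\ref{sec:prelim} we introduce the radial profiles and illustrate the method in the isotropic case. In \S\ref{sec:effective} we choose coordinates adapted to the ground state, deduce Theorem \ref{thm:main} from four propositions, and prove the two which concern the test functions and the Hardy inequality. The other two describe how the ground state concentrates, and are proved in \S\ref{sec:conc}. Appendix \ref{app:profiles} contains the estimates of the profiles, and Appendix \ref{app:technical} the proofs of two lemmas on the adapted coordinates. No step relies on a computer.

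\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and setup}

All statements below are made for sufficiently large $d$ and $n$. The letters $C,c$ stand for positive absolute constants. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Symbols $O(\cdot)$ have absolute constants too, except when they describe behaviour as $x\to0$ or $r\to0$.

Let $\lambda:=\lambda_1(\Omega)$, and let $u>0$ be a corresponding eigenfunction. Functions in $H^1_0(\Omega)$ are extended by zero, and integrals without a differential are taken with respect to Lebesgue measure in $\R^d$.

We use two universal inequalities. One is \eqref{eq:d+4}. The other is due to Yang \cite{Yang}, see also \cite{Ash02}:
\[
\lambda_{k+1}\le\left(1+\frac4d\right)\frac{\lambda_1+\dots+\lambda_k}{k},\qquad k\ge1.
\]
Taken together, with $k=d$, they give
\begin{equation}\label{eq:topgap}
\lambda_{d+1}\le\left(1+\frac4d\right)^2\lambda.
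\end{equation}

We also need two standard identities. Suppose that a function $F$ and a vector field $Y$ are locally Lipschitz in $\R^d\setminus\{0\}$, and that $F=O(1)$, $|\nabla F|+|Y|=O(|x|^{-1})$ and $\dv Y=O(|x|^{-2})$ as $x\to0$. Then $Fu\in H_0^1(\Omega)$, and
\begin{align}
\int|\nabla(Fu)|^2&=\int\left(\lambda F^2+|\nabla F|^2\right)u^2,\label{eq:IMS}\\
2\int f\,Y\cdot\nabla f&=-\int f^2\dv Y,\qquad f\in H^1_0(\Omega).\label{eq:IBP}
\end{align}
The first follows by testing the equation for $u$ with $F^2u$. The singularity at the origin is harmless in both, by the classical Hardy inequality and the density of $C_0^\infty(\Omega\setminus\{0\})$ in $H^1_0(\Omega)$.

\subsection{Radial profiles in a real dimension}\label{sec:profiles}

For a real number $n$, set
\[
\nu:=\frac n2-1,\qquad j=j(n):=j_{\nu,1},\qquad g=g(n):=j_{\nu+1,1}^2-j_{\nu,1}^2,\qquad\sigma(n):=\frac{n\,g(n)}{j(n)^2}.
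\]
In this notation, \eqref{eq:sum} becomes
\begin{equation}\label{eq:goal}
\sum_{k=2}^{d+1}(\lambda_k-\lambda)\le\sigma(d)\,\lambda.
\end{equation}
The three lemmas of this subsection are proved in Appendix \ref{app:profiles}.

\begin{lemma}\label{lem:sigma}
As $n\to\infty$, with $a=1.8557\ldots$,
\begin{gather*}
j^2=\frac{n^2}{4}+O\left(n^{4/3}\right),\qquad g=n+\frac{8a}{3}\nu^{1/3}+O(1),\\
\sigma(n)=4-\frac{8a}{3}\nu^{-2/3}+O\left(n^{-1}\right),\qquad\sigma'(n)=\frac{8a}{9}\nu^{-5/3}+O\left(n^{-2}\right).
\end{gather*}
\end{lemma}

For $0<r<1$, let
\[
U(r):=\sqrt r\,J_\nu(jr),\qquad V(r):=\frac{(n-1)(n-3)}{4r^2}-j^2,\qquad\text{so that }U''=VU.
\]
Following \cite{AB92}, define
\[
G(r):=\mathrm{const}\cdot\frac{J_{\nu+1}(j_{\nu+1,1}r)}{J_\nu(jr)}\quad\text{for }0\le r<1,\qquad G(r):=1\quad\text{for }r\ge1,
\]
with the constant chosen to make $G$ continuous. We further set
\begin{equation}\label{eq:profiles}
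\varphi:=\frac Gr,\qquad\xi:=1-G^2,\qquad\eta:=\sqrt\xi,\qquad\Theta:=gG^2-G'^2-(n-1)\varphi^2.
\end{equation}
The boundary layer has width $n^{-2/3}$, and we measure depth in it by
\[
t=t(r):=n^{2/3}\max\{\log(1/r),0\}.
\]
Note that $r^{-2}\le\er^{t}$ for all $r>0$.

\begin{lemma}\label{lem:profiles}
The functions \eqref{eq:profiles} have the following properties.
\begin{enumerate}[\rm(i)]
\item $G$ increases from $0$ to $1$ on $[0,1]$. The function $\varphi$ is positive, Lipschitz on $[0,\infty)$, and jointly continuous in $(n,r)$. The function $\eta$ is smooth on $[0,1]$, and its only zero there is a simple one at $r=1$.
\item On $(0,1)$, we have $(U^2\xi')'=2\Theta U^2$ and
\[
|V|\lesssim n^{4/3}\er^{t},\qquad|\Theta|\lesssim n^{1/3}\er^{2t},\qquad n^{-1}\min\{t,1\}^2\lesssim\xi\lesssim n^{-1}\er^{t}.
\]
\item On $(0,\infty)$, we have $\varphi+|r\varphi'|\lesssim\er^t$.
\item On $(1,\infty)$, we have $\Theta\ge n^{1/3}+(n-1)\left(1-r^{-2}\right)$.
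\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:corrector}
Let $h$ be continuous on $(0,1)$, with $|h|\le\er^{2t}$. Then there is a number $\overline h$, $|\overline h|\lesssim1$, such that
\[
k(r):=\frac1{U(r)^2}\int_0^r\left(h-\overline hG^2\right)U^2\,\dr r'
\]
satisfies $|k|\lesssim n^{-2/3}\min\{t,1\}\,\er^{2t}$ on $(0,1)$.
\end{lemma}

\subsection{An illustration: the isotropic case}

This subsection is not used later. Take $n=d$ and $r=|x|$, and scale $\Omega$ so that $\lambda=j^2$. Suppose that the functions $\varphi(r)x_iu$ are orthogonal to $u$ and to each other, and that \emph{their norms are equal}. By \eqref{eq:IMS} and the Rayleigh--Ritz principle,
\[
\sum_{k=2}^{d+1}(\lambda_k-\lambda)\le d\,\frac{\int\left(G'^2+(d-1)\varphi^2\right)u^2}{\int G^2u^2}=\sigma(d)\lambda-d\,\frac{\int\Theta u^2}{\int G^2u^2}.
\]
In \cite{AB92}, the inequality $\int\Theta u^2\ge0$ is obtained by rearrangement. It also follows from the positivity of $\Theta$ for $r>1$ and the identity
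\[
\int_{r<1}\Theta u^2=\int_{r<1}\psi^2\left|\nabla\frac{\eta u}{\psi}\right|^2,\qquad\psi:=r^{(1-d)/2}\,\eta\,U,
\]
which is a special case of \eqref{eq:Ridentity} below. Unlike rearrangement, this identity survives the passage from spheres to ellipsoids.

\section{Reduction to an effective dimension}\label{sec:effective}

\subsection{Adapted coordinates}

The following lemma, proved in \S\ref{proof:position}, extends Weinberger's centre of mass argument \cite{Wei} to second moments. The cap $20$ will keep all constants absolute.

\begin{lemma}\label{lem:position}
After a rigid motion and a dilation of $\Omega$, and after multiplying $u$ by a positive constant, there exist $\omega_1,\dots,\omega_d\in(0,20]$ with $\sum_i\omega_i=d$ which have the following property. Set
\[
y_i:=\omega_ix_i,\qquad r:=|y|,\qquad\mb:=\frac1d\sum_{i=1}^d\omega_i^3,\qquad n:=\frac d{\sqrt{\mb}},
\]
and let $\varphi$ be the profile in dimension $n$. Then $\lambda=\mb\,j(n)^2$, and
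\begin{equation}\label{eq:moments}
\int\varphi(r)x_iu^2=0,\qquad\int\varphi(r)^2x_ix_lu^2=\frac{\theta_i}{d\,\omega_i}\,\delta_{il},\qquad i,l=1,\dots,d,
\end{equation}
where $0<\theta_i\le1$, and $\theta_i=1$ whenever $\omega_i<20$.
\end{lemma}

These choices are fixed from now on. All objects from \S\ref{sec:profiles} are taken in dimension $n$ and evaluated at $r=|y|$. We denote by $\omega$ the diagonal matrix with entries $\omega_i$, and put
\[
I:=\{i:\omega_i=20\},\qquad N:=\#I\le\frac d{20},\qquad\eps^2:=\frac1d\sum_{i=1}^d(\omega_i-1)^2.
\]
The anisotropy enters through the following functions, which are homogeneous of degree zero:
\begin{gather*}
m_l:=\sum_i\omega_i^l\,\frac{y_i^2}{r^2},\qquad q:=m_2-\mb,\qquad s:=\left(\sum_i\left(\omega_i^2-\mb\right)^2\frac{y_i^2}{r^2}\right)^{1/2},\\
w:=\sum_i\frac{(\omega_i-1)^2}{\omega_i}\,\frac{y_i^2}{r^2},\qquad W:=w+\eps^2.
\end{gather*}
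One should think of $q$ as being of first order in $\omega-\operatorname{Id}$, and of $W$ as being of second order. Derivatives are always taken in $x$. Direct differentiation gives
\begin{equation}\label{eq:calculus}
\begin{gathered}
\nabla r=\frac{\omega y}{r},\qquad|\nabla r|^2=m_2,\qquad y\cdot\nabla r=rm_1,\qquad\Delta r=\frac{\Tr\omega^2-m_2}{r},\\
\dv\frac y{r^2}=\frac{d-2m_1}{r^2},\qquad\nabla r\cdot\nabla m_l=\frac{2(m_{l+2}-m_2m_l)}{r}.
\end{gathered}
\end{equation}
Finally, let
\[
\Gamma:=\int G^2u^2,\qquad\Ext:=\int_{r>1}\Theta u^2.
\]
By Lemma \ref{lem:profiles}(iv),
\begin{equation}\label{eq:exterior}
\int_{r>1}u^2\le n^{-1/3}\Ext,\qquad\int_{r>1}\left(1-r^{-2}\right)u^2\le\frac{\Ext}{n-1}.
\end{equation}

\begin{lemma}\label{lem:angular}
With the notation above,
\begin{enumerate}[\rm(i)]
\item $\Tr\omega^2=d(1+\eps^2)$, $\ 2\eps^2\le\mb-1\le22\eps^2$, $\ d/20\le n\le d$, and $\lambda=d^2/4+O(d^{4/3})$;
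\item both $m_1$ and $m_2m_{-1}$ are equal to $\sqrt{\mb}+q/2+O(W)$;
\item $|m_3-m_1m_2|\lesssim w$ and $0\le m_4-m_2^2\le s^2$, and moreover $q^2\le s^2\lesssim\min\{W,1\}$;
\item $|\nabla q|\lesssim s/r$ and $|\nabla W|\lesssim\sqrt d\,W/r$;
\item $\Gamma\le1$, $\ \int WG^2u^2\le2\eps^2$, and $\left|\int qG^2u^2\right|\lesssim N/d$.
\end{enumerate}
\end{lemma}

The proof is elementary, see \S\ref{proof:angular}.

\subsection{Main estimate and approach}

\begin{theorem}\label{thm:effective}
In the adapted coordinates,
\[
\sum_{k=2}^{d+1}(\lambda_k-\lambda)\le\sigma(n)\,\lambda+Cd\eps^2-\frac d4\,\Ext.
\]
\end{theorem}

We split the proof into four propositions. The first one says that $u$ has little mass deep inside the ellipsoid $\{r<1\}$, and that $m_2$ is concentrated near $\mb$.

\begin{prop}\label{prop:weights}
We have
\begin{align}
\int W\er^{8t}u^2&\lesssim\eps^2,\label{eq:agmon}\\
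\int q^2u^2&\lesssim d^{-2/3}\eps^2+d^{-1}\Ext.\label{eq:conc}
\end{align}
\end{prop}

Our test functions are $\varphi x_iu$. The second proposition estimates the quantities
\[
A_i:=\int|\nabla(\varphi x_i)|^2u^2.
\]

\begin{prop}\label{prop:test}
Let $h_0:=r\varphi\varphi'+\frac12r^2\varphi'^2$. Then
\begin{align}
\sum_{i=1}^d\omega_iA_i&\le\sqrt{\mb}\left(g\Gamma-\int\Theta u^2\right)+\int qh_0u^2+C\eps^2,\label{eq:testall}\\
\sum_{i\in I}A_i&\ge\frac N2\left(\Gamma-\frac{\Ext}{n-1}\right)-C\eps^2.\label{eq:testcap}
\end{align}
\end{prop}

The third proposition takes the place of rearrangement. For $0<r<1$, define
\begin{equation}\label{eq:field}
\kappa:=\frac{(\eta U)'}{\eta U},\qquad\beta:=\frac{d\,m_1-\Tr\omega^2}{2},\qquad\gamma:=\frac\beta{m_2}+\frac12,\qquad p:=-\frac{d}{2r^2}\,y+\left(\kappa+\frac\gamma r\right)\nabla r,
\end{equation}
and let
\[
v:=\eta u,\qquad\Rem:=\int_{r<1}|\nabla v-pv|^2.
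\]

\begin{prop}\label{prop:hardy}
Let $h_1:=\Theta+\xi V-\frac{3\xi}{4r^2}$ for $r<1$, and $h_1:=0$ for $r\ge1$. Then
\[
\mb\int\Theta u^2\ge\Rem+\mb\,\Ext-\int qh_1u^2-C\eps^2.
\]
\end{prop}

The only terms of first order in the anisotropy are those containing $q$. The last proposition absorbs them into $\Rem$ and $\Ext$.

\begin{prop}\label{prop:fluct}
Let $h:=h_0+h_1/\sqrt{\mb}$. Then
\[
\left|\int qhu^2\right|\le\frac{\Rem}{20}+\frac\Ext2+C\eps^2+Cd^{-2/3}N.
\]
\end{prop}

We first show how the two theorems follow.

\begin{proof}[Proof of Theorem \ref{thm:effective}]
By \eqref{eq:moments}, the $d-N$ functions $\varphi x_iu$ with $i\notin I$ are orthogonal to $u$ and to each other, and have squared norms $1/(d\omega_i)$. The Rayleigh--Ritz principle for sums of eigenvalues and \eqref{eq:IMS} show that the first $d-N$ gaps $\lambda_k-\lambda$ add up to at most $d\sum_{i\notin I}\omega_iA_i$. Each of the remaining $N$ gaps is at most $3d$, by \eqref{eq:topgap} and Lemma \ref{lem:angular}(i). Thus
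\begin{equation}\label{eq:RR}
\frac1d\sum_{k=2}^{d+1}(\lambda_k-\lambda)\le\sum_{i\notin I}\omega_iA_i+3N\le\sum_{i=1}^d\omega_iA_i-8\sum_{i\in I}A_i+3N.
\end{equation}
Since $1\le\sqrt{\mb}\le20$, inequality \eqref{eq:testall} and Propositions \ref{prop:hardy} and \ref{prop:fluct} give
\[
\sum_{i=1}^d\omega_iA_i\le\sqrt{\mb}\,g\Gamma-\frac{\Rem}{\sqrt{\mb}}-\sqrt{\mb}\,\Ext+\int qhu^2+C\eps^2\le\sqrt{\mb}\,g\Gamma-\frac{\sqrt{\mb}}2\,\Ext+C\eps^2+Cd^{-2/3}N.
\]
As $4N\le d/5=\sqrt{\mb}\,n/5$, we have $4N/(n-1)\le\sqrt{\mb}/4$. By \eqref{eq:testcap}, the right-hand side of \eqref{eq:RR} is therefore at most
\[
\left(\sqrt{\mb}\,g-4N\right)\Gamma+3N+Cd^{-2/3}N-\frac\Ext4+C\eps^2.
\]
Here $\sqrt{\mb}\,g\ge\sqrt{\mb}\,n=d\ge4N$ and $\Gamma\le1$, so this expression does not exceed $\sqrt{\mb}\,g-\Ext/4+C\eps^2$. It remains to observe that $d\sqrt{\mb}\,g=\mb\,ng=\sigma(n)\lambda$.
\end{proof}

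\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:sigma} and \ref{lem:angular}(i),
\[
\sigma(d)-\sigma(n)\ge cd^{-5/3}(d-n)=cd^{-2/3}\left(1-\mb^{-1/2}\right)\ge c'd^{-2/3}\eps^2.
\]
Since $\lambda\asymp d^2$, Theorem \ref{thm:effective} yields
\[
\sum_{k=2}^{d+1}(\lambda_k-\lambda)\le\sigma(d)\lambda-\left(c''d^{4/3}-Cd\right)\eps^2-\frac d4\,\Ext,
\]
and \eqref{eq:goal} follows for large $d$.

In the case of equality, $\eps=0$ and $\Ext=0$. Hence $\omega=\operatorname{Id}$ and $n=d$, so that $\lambda=j(d)^2$ is the first eigenvalue of the unit ball $\mathbb B$. By \eqref{eq:exterior}, $u$ vanishes outside $\mathbb B$. As $u>0$ in $\Omega$, we get $\Omega\subset\mathbb B$, and $u$ is a ground state of $\mathbb B$. This function is continuous and positive in $\mathbb B$ and belongs to $H^1_0(\Omega)$, so $\mathbb B\setminus\Omega$ has capacity zero. Conversely, removing a set of capacity zero from a ball does not change its spectrum.
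\end{proof}

\subsection{Proof of Proposition \ref{prop:test}}

We have $\nabla(\varphi x_i)=\varphi e_i+x_i\varphi'\nabla r$ and $\sum_i\omega_ix_i^2=r^2m_{-1}$. By \eqref{eq:calculus},
\[
\sum_i\omega_i|\nabla(\varphi x_i)|^2=d\varphi^2+2r\varphi\varphi'\,m_1+r^2\varphi'^2\,m_2m_{-1}.
\]
On the other hand, $G'=\varphi+r\varphi'$ and $\sqrt{\mb}\,n=d$, so
\[
\sqrt{\mb}\left(gG^2-\Theta\right)=d\varphi^2+\sqrt{\mb}\left(2r\varphi\varphi'+r^2\varphi'^2\right).
\]
By Lemmas \ref{lem:angular}(ii) and \ref{lem:profiles}(iii), the first expression minus the second equals $qh_0+O(W\er^{2t})$. Integrating against $u^2$ and using \eqref{eq:agmon}, we obtain \eqref{eq:testall}.

Let now $i\in I$. Then $m_2\le\omega_i^2$, and therefore
\[
|\nabla(\varphi x_i)|^2\ge\frac{\varphi^2}2-x_i^2\varphi'^2m_2\ge\frac{\varphi^2}2-(r\varphi')^2\,\frac{y_i^2}{r^2}.
\]
Since $\sum_{i\in I}y_i^2/r^2\le w$, the last terms contribute $O(\eps^2)$ in total, again by \eqref{eq:agmon}. Finally, $\varphi^2\ge G^2$ for $r\le1$, and $\varphi^2=G^2-(1-r^{-2})$ for $r>1$. Together with \eqref{eq:exterior}, this proves \eqref{eq:testcap}.\qed

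\subsection{Proof of Proposition \ref{prop:hardy}}

By Lemma \ref{lem:profiles}(i), the field $\eta p$ is bounded near $r=1$. The field $\xi p$ vanishes there, and its extension by zero is locally Lipschitz away from the origin. We may therefore expand the square in $\Rem$ and apply \eqref{eq:IBP} with $Y=\xi p$ and \eqref{eq:IMS} with $F=\eta$. This gives
\begin{equation}\label{eq:Rexpand}
\Rem=\int|\nabla v|^2+\int_{r<1}\left(\dv p+|p|^2\right)v^2=\int_{r<1}\left(\lambda\xi+m_2\eta'^2+\xi\left(\dv p+|p|^2\right)\right)u^2.
\end{equation}

Write $b:=\kappa+\gamma/r$. By \eqref{eq:calculus} and the identity $d\,m_1-\Tr\omega^2+m_2=2m_2\gamma$,
\[
\dv p+|p|^2=-\frac{d^2/4-d\,m_1}{r^2}+m_2b^2-\frac{2m_2\gamma b}{r}+\nabla r\cdot\nabla b.
\]
Here
\[
b^2-\frac{2\gamma b}r=\kappa^2-\frac{\gamma^2}{r^2},\qquad\nabla r\cdot\nabla b=m_2\kappa'-\frac{m_2\gamma}{r^2}+\frac{\nabla r\cdot\nabla\gamma}{r},\qquad m_2(\gamma^2+\gamma)=\frac{\beta^2}{m_2}+2\beta+\frac{3m_2}4.
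\]
Computing $\nabla r\cdot\nabla\gamma$ from \eqref{eq:calculus}, we arrive at
\[
\dv p+|p|^2=m_2\left(\kappa^2+\kappa'\right)-\frac{\mathcal B}{r^2},
\]
where
\[
\mathcal B:=\frac{d^2}4-\Tr\omega^2+\frac{3m_2}4+\frac{\beta^2}{m_2}+\frac{2\beta\left(m_4-m_2^2\right)}{m_2^2}-\frac{d\left(m_3-m_1m_2\right)}{m_2}.
\]
Further, $\kappa^2+\kappa'=(\eta U)''/(\eta U)$, so by Lemma \ref{lem:profiles}(ii),
\[
\xi\left(\kappa^2+\kappa'\right)+\eta'^2=\frac{\xi''}2+\frac{\xi'U'}{U}+\xi V=\Theta+\xi V.
\]
Substitution into \eqref{eq:Rexpand} yields the exact identity
\begin{equation}\label{eq:Ridentity}
\Rem=\int_{r<1}\left(m_2(\Theta+\xi V)+\xi\left(\lambda-\frac{\mathcal B}{r^2}\right)\right)u^2.
\end{equation}

We claim that
\begin{equation}\label{eq:Bbound}
\mathcal B\ge\frac{d^2}4-d+\frac{3m_2}4-CdW.
\end{equation}
First, $\Tr\omega^2\le d+dW$. Where $m_2\ge\frac14$, we drop the term $\beta^2/m_2$ and use $|\beta|\lesssim d$ together with Lemma \ref{lem:angular}(iii). Where $m_2<\frac14$, we have $m_1\le\sqrt{m_2}<\frac12$. Hence $\beta\le-d/4$ and $20w\ge(m_1-1)^2>\frac14$. Since $m_3\le20m_2$ and $m_4\le400m_2$, it follows that
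\[
\frac{m_3-m_1m_2}{m_2}\le20\lesssim W,\qquad\frac{\beta^2}{m_2}+\frac{2\beta\left(m_4-m_2^2\right)}{m_2^2}\ge\frac{|\beta|\left(|\beta|-800\right)}{m_2}\ge0.
\]
This proves \eqref{eq:Bbound}.

The effective dimension now enters. As $\lambda=\mb j^2$, $\mb n^2=d^2$ and $\mb n\ge d$,
\[
\mb V+\lambda=\frac{\mb(n-1)(n-3)}{4r^2}\le\frac1{r^2}\left(\frac{d^2}4-d+\frac{3\mb}4\right).
\]
Combining this with \eqref{eq:Bbound}, we get
\[
\lambda-\frac{\mathcal B}{r^2}\le-\mb V-\frac{3q}{4r^2}+\frac{CdW}{r^2}.
\]
Since $d\,\xi/r^2\lesssim\er^{2t}$, the bracket in \eqref{eq:Ridentity} is at most $\mb\Theta+qh_1+CW\er^{2t}$. The proposition follows from \eqref{eq:agmon} after adding $\mb\,\Ext$ to both sides.\qed

\section{Concentration of the ground state}\label{sec:conc}

If $\eps=0$, then $W$ and $q$ vanish identically, and Propositions \ref{prop:weights} and \ref{prop:fluct} are trivial. We therefore assume that $\eps>0$, so that $W>0$.

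Let $\mathcal Df:=\nabla f+\frac{d}{2r^2}\,yf$. For any $F$ admissible in \eqref{eq:IMS}, formulae \eqref{eq:IMS}, \eqref{eq:IBP} and \eqref{eq:calculus} give
\begin{equation}\label{eq:DF}
0\le\int|\mathcal D(Fu)|^2=\int\left(\left(\lambda-\frac{d^2}{4r^2}+\frac{d\,m_1}{r^2}\right)F^2+|\nabla F|^2\right)u^2.
\end{equation}

\subsection{Proof of Proposition \ref{prop:weights}: decay in the interior}

We argue in the manner of Agmon \cite{Agm}. For $L\ge1$, take
\[
F:=\sqrt W\left(\er^{4\min\{t,L\}}-1\right),
\]
which vanishes for $r\ge1$. By Lemma \ref{lem:angular}(iv) and the bound $|\nabla t|\lesssim d^{2/3}/r$,
\[
|\nabla F|^2\lesssim d^{4/3}r^{-2}\,W\er^{8\min\{t,L\}}.
\]
For $t\ge1$, the right-hand side is $\lesssim d^{4/3}F^2/r^2$, and so the bracket in \eqref{eq:DF} is at most
\[
\left(\lambda-\frac{d^2/4-Cd^{4/3}}{r^2}\right)F^2.
\]
Recall that $\lambda\le d^2/4+Cd^{4/3}$, and note that $r^{-2}\ge1+2d^{-2/3}t$ for $r<1$. Hence there is an absolute constant $t_*\ge1$ such that the bracket is at most $-d^{4/3}F^2$ for $t\ge t_*$. For $0<t<t_*$, it is $\lesssim d^{4/3}W$. Thus \eqref{eq:DF} implies
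\[
\int_{t\ge t_*}F^2u^2\lesssim\int_{t<t_*}Wu^2.
\]
On the set $\{t<t_*\}$, which includes $\{r\ge1\}$, we have $G\ge\frac12$ by Lemma \ref{lem:profiles}(ii). Letting $L\to\infty$ and using Lemma \ref{lem:angular}(v), we obtain
\[
\int W\er^{8t}u^2\lesssim\int_{t<t_*}Wu^2\lesssim\int WG^2u^2\lesssim\eps^2.
\]
This is \eqref{eq:agmon}.

\subsection{Proof of Proposition \ref{prop:weights}: angular concentration}

This time take $F:=\min\{W,1\}^{1/2}$, for which $|\nabla F|^2\lesssim dF^2/r^2$. We have $F\mathcal Du=\mathcal D(Fu)-u\nabla F$ and
\[
\lambda-\frac{d^2}{4r^2}\le Cd^{4/3}+\frac{d^2}4\max\left\{1-r^{-2},0\right\}.
\]
Therefore \eqref{eq:DF}, \eqref{eq:agmon} and \eqref{eq:exterior} give
\begin{equation}\label{eq:weightedD}
\int F^2|\mathcal Du|^2\lesssim d^{4/3}\int W\er^tu^2+d^2\int_{r>1}\left(1-r^{-2}\right)u^2\lesssim d^{4/3}\eps^2+d\,\Ext.
\end{equation}

Consider the vector field $e:=(\omega^2-\mb)y/r$. It satisfies $|e|=s$ and $y\cdot e=qr$. By the definition of $\mb$, the divergence of $(\omega^2-\mb)y$ equals $\sum_i\omega_i(\omega_i^2-\mb)=0$, and so $|\dv e|\lesssim s/r$. By Lemma \ref{lem:angular}(iii) and (iv), the field $Y:=qe$ satisfies $|Y|\lesssim|q|F$ and $|\dv Y|\lesssim W/r$. Formula \eqref{eq:IBP} now reads
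\[
d\int\frac{q^2}{r}\,u^2=\int u^2\dv Y+2\int u\,Y\cdot\mathcal Du.
\]
Let $X:=\int q^2u^2$. As $q$ is bounded, \eqref{eq:exterior} shows that the region $r>2$ contributes $O(d^{-1}\Ext)$ to $X$. In the region $r\le2$ we use the last identity, and get
\[
X\lesssim d^{-1}\Ext+d^{-1}\eps^2+d^{-1}X^{1/2}\left(\int F^2|\mathcal Du|^2\right)^{1/2}.
\]
In view of \eqref{eq:weightedD}, this implies \eqref{eq:conc}.\qed

\subsection{Proof of Proposition \ref{prop:fluct}}

By Lemma \ref{lem:profiles}, $|h|\lesssim d^{1/3}\er^{2t}$ on $(0,\infty)$, and $h=O(r^{-2})$ as $r\to0$. Lemma \ref{lem:corrector} provides a number $\overline h$ and a function $k$ on $(0,1)$ such that, with $f:=h-\overline hG^2$,
\begin{equation}\label{eq:kbounds}
|\overline h|\lesssim d^{1/3},\qquad|f|\lesssim d^{1/3}\er^{2t},\qquad\frac{(U^2k)'}{U^2}=f,\qquad|k|\lesssim d^{-1/3}\min\{t,1\}\,\er^{2t}.
\end{equation}
The errors will be expressed through
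\[
X_1:=d^{1/3}\int q^2\er^{4t}u^2.
\]
By the Cauchy--Schwarz inequality, the bound $q^2\lesssim W$, and Proposition \ref{prop:weights},
\begin{equation}\label{eq:X1}
X_1\lesssim d^{1/3}\eps\left(d^{-2/3}\eps^2+d^{-1}\Ext\right)^{1/2}\lesssim\eps^2+d^{-1/3}\Ext.
\end{equation}
We split
\begin{equation}\label{eq:split}
\int qhu^2=\overline h\int qG^2u^2+\int_{r>1}qfu^2+\int_{r<1}qfu^2.
\end{equation}
The first term is $O(d^{-2/3}N)$ by Lemma \ref{lem:angular}(v). The second is $O\left((\Ext X_1)^{1/2}\right)$ by \eqref{eq:exterior}.

To treat the third term, consider the field $Z:=(k/\xi)\,q\,\nabla r$ for $0<r<1$. From \eqref{eq:calculus} and \eqref{eq:field},
\[
\Delta r+2p\cdot\nabla r=2m_2\kappa.
\]
Since $2\kappa=(\xi U^2)'/(\xi U^2)$, it follows that
\[
\xi\left(\dv Z+2p\cdot Z\right)=qm_2\,\frac{(U^2k)'}{U^2}+k\,\nabla r\cdot\nabla q=qm_2f+k\,\nabla r\cdot\nabla q.
\]
The field $\xi Z$ vanishes at $r=1$, and its extension by zero is locally Lipschitz away from the origin. Moreover, $k=O(r^{-1})$ and $k'=O(r^{-2})$ as $r\to0$. We can therefore apply \eqref{eq:IBP} with $Y=\xi Z$. Writing $m_2=\mb+q$, we get
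\[
\mb\int_{r<1}qfu^2=-2\int_{r<1}vZ\cdot(\nabla v-pv)-\int_{r<1}q^2fu^2-\int_{r<1}k\,(\nabla r\cdot\nabla q)\,u^2.
\]
By \eqref{eq:kbounds} and the lower bound on $\xi$ in Lemma \ref{lem:profiles}(ii),
\[
|vZ|^2=m_2q^2\,\frac{k^2}\xi\,u^2\lesssim d^{1/3}q^2\er^{4t}u^2,
\]
so the first integral on the right is $O\left((\Rem X_1)^{1/2}\right)$. The second is $O(X_1)$. The third is $O(\eps^2)$ by \eqref{eq:agmon}, because $|\nabla r\cdot\nabla q|=2(m_4-m_2^2)/r\lesssim W\er^t$.

Returning to \eqref{eq:split}, we conclude that
\[
\left|\int qhu^2\right|\le\frac\Rem{20}+\frac\Ext4+CX_1+C\eps^2+Cd^{-2/3}N,
\]
and \eqref{eq:X1} completes the proof.\qed

\appendix
\titleformat{\section}{\normalfont\large\bfseries\filcenter}{Appendix \thesection.}{1ex}{}

\section{Properties of the radial profiles}\label{app:profiles}

\subsection{Proof of Lemma \ref{lem:sigma}}

We use two known facts. First, as $\nu\to\infty$, the zero $j_{\nu,1}$ has a complete asymptotic expansion \cite[\S10.21(vii)]{dlmf}
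\begin{equation}\label{eq:olver}
j_{\nu,1}\sim\nu\sum_{l=0}^\infty a_l\nu^{-2l/3},\qquad a_0=1,\quad a_1=a.
\end{equation}
Second, $j_{\nu,1}$ is a concave function of $\nu\ge0$ \cite{Elb}.

Concavity allows us to differentiate \eqref{eq:olver} once. Indeed, let $P$ be a partial sum with $j_{\nu,1}-P(\nu)=O(\nu^{-2L})$, where $L\ge1$ is arbitrary and the constant depends on $L$. The derivative of $j_{\nu,1}$ lies between the forward and backward difference quotients with step $\nu^{-L}$. As $P''$ is bounded, both quotients equal $P'(\nu)+O(\nu^{-L})$.

From \eqref{eq:olver},
\[
j_{\nu+1,1}-j_{\nu,1}=1+\frac a3\nu^{-2/3}+O\left(\nu^{-4/3}\right),\qquad j_{\nu+1,1}+j_{\nu,1}=2\nu+2a\nu^{1/3}+O(1),
\]
and $j^2=\nu^2+2a\nu^{4/3}+O(\nu^{2/3})$. This gives the formulae for $j^2$, $g$ and $\sigma$. Since $\sigma$ is a rational function of $\nu$, $j_{\nu,1}$ and $j_{\nu+1,1}$, it has a complete expansion in powers of $\nu^{-1/3}$, which can also be differentiated once. The formula for $\sigma'$ follows, as $\dr\nu/\dr n=\frac12$.\qed

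\subsection{Integrals against $U^2$}

\begin{lemma}\label{lem:S}
Let $K\in\{1,2\}$, and let $f$ be a measurable function on $(0,1)$ with $|f|\le\er^{Kt}$. Then
\[
\int_0^1|f|U^2\,\dr r\lesssim\int_{\{0<t<1\}}U^2\,\dr r.
\]
If in addition $\int_0^1fU^2\,\dr r=0$, then
\[
\frac1{U(r)^2}\left|\int_0^rfU^2\,\dr r'\right|\lesssim n^{-2/3}\min\{t,1\}\,\er^{Kt}.
\]
\end{lemma}

\begin{proof}
The function $H(t):=J_\nu\left(j\exp(-n^{-2/3}t)\right)$ is positive for $t>0$ and vanishes at $t=0$. Both $H$ and $H'$ tend to zero as $t\to\infty$. Bessel's equation becomes
\[
H''=Q_nH,\qquad Q_n(t):=n^{-4/3}\left(\nu^2-j^2\exp\left(-2n^{-2/3}t\right)\right).
\]
The function $Q_n$ is increasing and, by \eqref{eq:olver}, converges to $t/2-2^{-1/3}a$ locally uniformly as $n\to\infty$.

Consequently, $H/H'(0)$ converges in $C^1[0,25]$ to a solution of the limiting equation with initial data $(0,1)$. This solution is non-negative and non-trivial, and hence positive on $(0,24]$. Since $U=\sqrt r\,H$, we get
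\begin{equation}\label{eq:Unear}
U\asymp H'(0)\,t\qquad\text{for }0<t\le24.
\end{equation}
For $t\ge24$ we have $Q_n\ge9$, and so $(H'+3H)'\ge3(H'+3H)$. As $H'+3H\to0$, this forces $H'+3H\le0$. Thus
\begin{equation}\label{eq:Ufar}
U(r')\le U(r)\,\er^{-3(t(r')-t(r))}\qquad\text{whenever }t(r')\ge t(r)\ge24.
\end{equation}

We have $|\dr r|=n^{-2/3}r\,\dr t$. The first claim is immediate from \eqref{eq:Unear} and \eqref{eq:Ufar}. For $t\ge24$, the second claim follows from \eqref{eq:Ufar}. For $t<24$, we replace $\int_0^r$ by $-\int_r^1$ and use \eqref{eq:Unear}.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:profiles} and \ref{lem:corrector}}

The numerator and the denominator of $G$ have simple zeros at $r=1$, and vanish to orders $\nu+1$ and $\nu$ at $r=0$. Hence $\varphi$ is positive and analytic on $[0,1]$, and jointly continuous in $(n,r)$. It equals $1/r$ for $r\ge1$, so it is Lipschitz.

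The function $GU$ solves $(GU)''=\left(V+(n-1)r^{-2}-g\right)GU$, that is,
\begin{equation}\label{eq:Gode}
\left(U^2G'\right)'=\left(\frac{n-1}{r^2}-g\right)GU^2.
\end{equation}
The right-hand side is first positive and then negative, and $U^2G'$ vanishes at both ends of $[0,1]$. Therefore $G'>0$ on $(0,1)$. The identity $(U^2\xi')'=2\Theta U^2$ follows from \eqref{eq:Gode} and $\xi'=-2GG'$.

For $r<1$ we have $r^{-2}-1\lesssim n^{-2/3}t\,\er^{t/2}$. Lemma \ref{lem:sigma} then gives
\[
|V|\lesssim n^{4/3}\er^t,\qquad\left|\frac{n-1}{r^2}-g\right|\lesssim n^{1/3}\er^t.
\]
Applying Lemma \ref{lem:S} with $K=1$ to \eqref{eq:Gode}, we obtain
\[
0\le G'\lesssim n^{-1/3}\min\{t,1\}\,\er^t,\qquad\text{and hence}\qquad\xi\le2(1-G)\lesssim n^{-1}\min\{t,1\}^2\er^t.
\]
These bounds imply the estimate for $\Theta$ in part (ii). They also imply part (iii), because $r\varphi'=G'-\varphi$ and $\varphi\le1/r$.

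By Lemma \ref{lem:sigma}, there is an absolute constant $t_1\in(0,1)$ such that $g-(n-1)r^{-2}\gtrsim n^{1/3}$ for $t\le t_1$. In this range $G\ge\frac12$. Integrating \eqref{eq:Gode} from $r$ to $1$ and using \eqref{eq:Unear}, we get $G'\gtrsim n^{-1/3}t$, and so $\xi\gtrsim n^{-1}t^2$. The lower bound on $\xi$ for $t>t_1$ follows by monotonicity. In particular, the analytic function $\xi$ has a zero of order exactly two at $r=1$, which gives the assertion about $\eta$.

For $r>1$ we have $\Theta=(g-n+1)+(n-1)(1-r^{-2})$, and part (iv) follows from Lemma \ref{lem:sigma}. This completes the proof of Lemma \ref{lem:profiles}.

To prove Lemma \ref{lem:corrector}, take
\[
\overline h:=\frac{\int_0^1hU^2\,\dr r}{\int_0^1G^2U^2\,\dr r}.
\]
Since $G\ge\frac12$ for $t<1$, the first claim of Lemma \ref{lem:S} shows that $|\overline h|\lesssim1$. The second claim, applied to $h-\overline hG^2$ with $K=2$, gives the bound on $k$.\qed

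\section{Proofs of the lemmas on adapted coordinates}\label{app:technical}

\subsection{Proof of Lemma \ref{lem:position}}\label{proof:position}

Let $\mathcal K$ be the compact convex set of symmetric matrices $\omega$ with $0\le\omega\le20\operatorname{Id}$ and $\Tr\omega=d$. Let $\Pi$ be the nearest-point projection onto $\mathcal K$ in the Hilbert--Schmidt norm. For $\omega\in\mathcal K$, the number $\mb:=d^{-1}\Tr\omega^3$ lies in $[1,400]$. Set
\[
n:=\frac d{\sqrt{\mb}},\qquad\rho:=j(n)\sqrt{\frac{\mb}{\lambda}}.
\]
For $x_0$ in the closed convex hull of $\Omega$, let $\Phi(x):=\varphi\left(|\omega(x-x_0)|/\rho\right)>0$, where $\varphi$ is the profile in dimension $n$, and define the positive definite matrix
\[
M:=\int\Phi^2\,(x-x_0)(x-x_0)^{T}u^2.
\]
By Lemma \ref{lem:profiles}(i), the map
\[
(x_0,\omega)\mapsto\left(\frac{\int\Phi\,x\,u^2}{\int\Phi\,u^2},\ \Pi(\omega-\omega M-M\omega)\right)
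\]
is continuous, and so it has a fixed point by Brouwer's theorem. At this point, $\int\Phi\,(x-x_0)u^2=0$, and $\omega$ minimises the linear functional
\[
\omega'\mapsto\Tr(S\omega'),\qquad S:=\omega M+M\omega,
\]
over $\omega'\in\mathcal K$.

The set $\mathcal K$ is invariant under orthogonal conjugation, so minimality implies that $[\omega,S]=[\omega^2,M]$ vanishes. As $\omega\ge0$, the matrices $\omega$ and $M$ commute. We move $x_0$ to the origin and rotate the axes so that both matrices are diagonal, with entries $\omega_i$ and $M_i$.

If $\omega_i<20$ and $\omega_l>0$, we can increase $\omega_i$ at the expense of $\omega_l$ without leaving $\mathcal K$. Minimality then gives $\omega_iM_i\ge\omega_lM_l>0$. Since $\Tr\omega=d$, indices of both kinds exist. It follows that all $\omega_i$ are positive, that the products $\omega_iM_i$ with $\omega_i<20$ have a common value, and that the other products do not exceed this value.

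Finally, we dilate $\Omega$ so that $\rho=1$, which means $\lambda=\mb j(n)^2$, and multiply $u$ by a constant so that the common value becomes $1/d$.\qed

\subsection{Proof of Lemma \ref{lem:angular}}\label{proof:angular}

(i) The formula for $\Tr\omega^2$ follows from $\sum_i(\omega_i-1)=0$. So do the bounds on $\mb-1$, in view of the identity
\[
\omega_i^3-1=3(\omega_i-1)+(\omega_i+2)(\omega_i-1)^2.
\]
Since $\mb\le400$, we have $d/20\le n\le d$ and $\eps\lesssim1$. The formula for $\lambda=\mb j^2$ follows from Lemma \ref{lem:sigma}.

For the remaining parts, we regard the numbers $\pi_i:=y_i^2/r^2$ as probabilities, so that $m_l$ is the mean of $\omega_i^l$. Put
\[
z:=m_1-1,\qquad w_0:=\sum_i(\omega_i-1)^2\pi_i,\qquad\text{so that}\quad z^2\le w_0\lesssim\min\{w,1\}.
\]

(ii) We have $m_2=1+2z+w_0$ and $m_{-1}=1-z+w$. Hence
\[
m_2m_{-1}=1+z-2z^2+(1-z)w_0+m_2w=1+z+O(w).
\]
It remains to note that $q=2z+O(W)$ and $\sqrt{\mb}=1+O(\eps^2)$.

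(iii) The variances of $\omega_i$ and $\omega_i^2$ are $O(w_0)$, and therefore so is their covariance $m_3-m_1m_2$. Next, $s^2=(m_4-m_2^2)+q^2$. Finally, $|\omega_i^2-\mb|\lesssim|\omega_i-1|+\eps^2$, which gives $s^2\lesssim w_0+\eps^4\lesssim\min\{W,1\}$.

(iv) For any numbers $b_i$, their mean $\overline b=\sum_ib_i\pi_i$ satisfies $\partial_i\overline b=2\omega_iy_i(b_i-\overline b)/r^2$. Taking $b_i=\omega_i^2$, we get $r^2|\nabla q|^2\lesssim m_4-m_2^2\le s^2$. Taking $b_i=(\omega_i-1)^2/\omega_i$ and using $(\omega_i-1)^2\le d\eps^2$, we get
\[
r^2|\nabla W|^2\lesssim\sum_i(\omega_i-1)^4\pi_i+m_2w^2\lesssim d\eps^2w+w^2\lesssim dW^2.
\]

(v) By \eqref{eq:moments}, $\int\pi_iG^2u^2=\theta_i\omega_i/d$. Thus $\Gamma\le1$ and $\int wG^2u^2\le\eps^2$. Since $\sum_i\omega_i(\omega_i^2-\mb)=0$, we also have
\[
\int qG^2u^2=-\frac1d\sum_{i\in I}(1-\theta_i)\,\omega_i\left(\omega_i^2-\mb\right)=O\left(\frac Nd\right).
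\]
This completes the proof.\qed

\end{document}
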